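\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2.}\par\smallskip}

\title{Perfect packings of tight trees into hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ehard and Joos proposed analogues for $k$-uniform hypergraphs of Ringel's conjecture and of the tree packing conjecture. Their work gives approximate versions of both for trees of bounded degree. We prove both conjectures exactly, for every $k\ge3$, $\alpha>0$ and large $n$, for all tight trees in which no $k-1$ vertices lie in more than $n^{1-\alpha}$ edges. The degrees of smaller sets, and in particular of vertices, are unrestricted.

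Both results follow from a general theorem. A dense quasirandom $k$-graph decomposes into any family of possibly spanning $k$-graphs of bounded tree-width that have the right total size and obey this codegree bound, provided that a positive proportion of the edges lie in tight trees which are far from spanning. There are no further divisibility conditions.
\end{abstract}

\maketitle

\section{Introduction}

When can the edges of a complete graph or hypergraph be partitioned into prescribed subgraphs? For subgraphs of fixed size, divisibility is the only obstacle once the host is large. This is due to Wilson for graphs, and to Keevash~\cite{K14} and Glock, K\"uhn, Lo and Osthus~\cite{GKLO} for hypergraphs.

For subgraphs that grow with the host, two problems on trees have shaped the subject. Ringel conjectured in 1963 that every tree with $m$ edges decomposes $K_{2m+1}$. The tree packing conjecture of Gy\'arf\'as and Lehel from 1976 asserts that any trees of orders $1,\dots,n$ decompose $K_n$. For large trees of bounded degree, both were proved by Joos, Kim, K\"uhn and Osthus~\cite{JKKO}. Ringel's conjecture for large $m$ was settled by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}. Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT}, building on~\cite{ABCT}, proved the tree packing conjecture for large $n$ and maximum degree at most $cn/\log n$.

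Such proofs usually start from an approximate decomposition. A general source of these is the blow-up lemma for approximate decompositions of Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT}. Ehard and Joos~\cite{EJ1} reproved it by means of pseudorandom hypergraph matchings, and then extended it to hypergraphs of bounded degree~\cite{EJ2}. Exact decompositions of hypergraphs into large connected subgraphs are very recent. Lang, Piga and Sanhueza-Matamala~\cite{LPS} obtained decompositions into Hamilton cycles and tight Hamilton paths, and report independent work of Keevash and Staden. Fan and Lu~\cite{FL} obtained decompositions into tight cycle factors. In this paper we treat trees of arbitrary shape.

\subsection{Trees in hypergraphs}

A \emph{$k$-graph} is a $k$-uniform hypergraph, and we call any set of $k-1$ vertices a \emph{face}. A \emph{$k$-tree}, or tight tree, is obtained from a single edge by repeatedly adding an edge that consists of a new vertex and a face of an existing edge. A family $\cH$ \emph{packs} into $G$ if $G$ contains edge-disjoint copies of its members, and it \emph{decomposes} $G$ if these copies can be chosen to cover $G$. Ehard and Joos~\cite{EJ2} made the following conjectures, which for $k=2$ are the two problems above.

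\begin{conj}\label{conj:R}
Every $k$-tree with $m$ edges decomposes the complete $k$-graph $K^{(k)}_{km+k-1}$.
\end{conj}

\begin{conj}\label{conj:GL}
Suppose that a family consists of $\binom{n-i-1}{k-2}$ many $k$-trees with $i$ edges for each $i\in[n-k+1]$. Then it decomposes $K_n^{(k)}$.
\end{conj}

The main result of~\cite{EJ2} implies approximate forms of both conjectures when the vertex degrees are bounded.

\subsection{Main result}

The \emph{codegree} of a $k$-graph is the largest number of edges containing a face. Its \emph{shadow} is the graph of all pairs that lie in an edge, and its \emph{tree-width} is that of its shadow. Thus a $k$-tree has tree-width $k-1$. For a face $S$, let $N_G(S):=\{v\colon S\cup\{v\}\in E(G)\}$. A $k$-graph $G$ on $n$ vertices is \emph{$(\eps,t,p)$-typical} if $|\bigcap_{S\in\cS}N_G(S)|=(1\pm\eps)p^{|\cS|}n$ for every set $\cS$ of at most $t$ faces.

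\begin{theorem}\label{thm:main}
For all $k\ge3$ and $\alpha\in(0,1/4]$, there exist $t,n_0$ such that the following holds for all $n\ge n_0$ and $p\ge\alpha$. Suppose $G$ is an $(n^{-\alpha},t,p)$-typical $k$-graph on $n$ vertices. Suppose $\cH$ is a family of $k$-graphs with $\sum_{H\in\cH}e(H)\le e(G)$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item every member has at most $n$ vertices, tree-width at most $\alpha^{-1}$ and codegree at most $n^{1-\alpha}$;
\item the members that are $k$-trees on at most $(1-\alpha)n$ vertices have at least $\alpha e(G)$ edges in total.
\end{enumerate}
Then $\cH$ packs into $G$.
\end{theorem}

The theorem applies to $K_n^{(k)}$ and, with high probability, to binomial random $k$-graphs of constant density. It is a hypergraph counterpart of the perfect packing theorems in~\cite{ABCHPT,ABCT,JKKO}. The members of $\cH$ may be spanning, and all edges of a member may share $k-2$ vertices.

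\subsection{Applications}

We obtain both conjectures under a polynomial bound on the codegree. In the first of them the trees need not be isomorphic.

\begin{theorem}\label{thm:R}
Let $k\ge3$ and $\alpha>0$, and let $m$ be sufficiently large. Any $\binom{km+k-1}{k-1}$ many $k$-trees, each with $m$ edges and codegree at most $m^{1-\alpha}$, decompose $K^{(k)}_{km+k-1}$.
\end{theorem}

\begin{theorem}\label{thm:GL}
Let $k\ge3$ and $\alpha>0$, and let $n$ be sufficiently large. Conjecture~\ref{conj:GL} holds for all families of $k$-trees of codegree at most $n^{1-\alpha}$.
\end{theorem}

We do not settle the conjectures for trees of larger codegree; see Section~\ref{sec:app}.

\section{Proof sketch}

A tree has many leaves or many bare paths, a dichotomy familiar from~\cite{Kr}. In a $k$-tree, some vertices may persist along a whole bare path, but a pigeonhole argument yields segments in which every vertex is either permanent or short-lived. We set aside many isomorphic leaves or segments, which we call \emph{pieces}.

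In Section~\ref{sec:approx} we embed everything else. As in~\cite{EJ1,EJ2}, we embed one layer of all guests at a time, using the matching theorem of Ehard, Glock and Joos~\cite{EGJ}. To cope with unbounded degrees, we take the layers from tree-decompositions of logarithmic depth. Each vertex then has boundedly many earlier neighbours, and these lie in distinct layers. This lets us follow the process with explicit weights, which play the role of the edge testers in~\cite{EJ1,EJ2}.

The main difficulty is to cover the remaining edges exactly. The proofs in~\cite{EJ1,FL,LPS} use Keevash's theorems on designs at this point. We build an absorber directly, and the only freedom we use is to move a single vertex $x$ of a piece while its link stays fixed. If $x$ has degree $d$, such a move preserves all vertex degrees modulo $d$. We show that this and the number of edges are the only invariants: boundedly many moves can switch between any bounded $k$-graphs that agree in these respects. Our switchers are related to the transformers of~\cite{BKLO} and to the swaps of~\cite{FL}.

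We arrange the switchers along a robustly matchable graph of Montgomery~\cite{M}. The resulting degree discrepancies are fed into chains of further switchers, which act as counters modulo $d$. Only $o(n^2)$ residues remain, and for $k\ge3$ one leaf from each guest is enough to absorb them. The outcome resembles the omni-absorbers of Delcourt and Postle~\cite{DP}. It can take up any subset of a given size of a sparse reserve.

The absorber is much larger than its capacity, so the irregularity it causes has to be corrected. We do this with a fractional version of the switchers, in the spirit of the boosting in~\cite{GKLO}. One more matching then leaves so few edges that they can be covered with the help of the reserve.

\section{Preliminaries}

\subsection{Notation}

We identify a hypergraph with its edge set and with the indicator vector of that set. We write $S+v$ for $S\cup\{v\}$. The \emph{link} of $x$ in $H$ is the set of faces $S$ with $S+x\in H$. A \emph{leaf} is a vertex of degree one, and a \emph{$k$-forest} is a vertex-disjoint union of $k$-trees. Two vertices are \emph{neighbours} if they lie in a common edge. Implicit constants, including those hidden in the word `bounded', depend only on $k$ and $\alpha$.

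\subsection{Probabilistic and structural tools}

We use the inequalities of Chernoff and McDiarmid, and the following standard variant of the former.

\begin{fact}\label{fact:mart}
Suppose $Z_1,\dots,Z_m\in[0,b]$ are revealed in turn, and that the sum of their conditional expectations given the past is always at most $\mu$. Then $\pr[\sum_i Z_i\ge2\mu]\le\exp(-\mu/3b)$.
\end{fact}

\begin{theorem}[Bodlaender~\cite{B}]\label{thm:Bod}
Every graph on $n$ vertices of tree-width at most $w$ has a rooted tree-decomposition of width at most $3w+2$ and depth $O(\log n)$.
\end{theorem}

\begin{theorem}[Montgomery~{\cite[Lemma~10.7]{M}}]\label{thm:Mont}
For all large $m$ there is a bipartite graph of maximum degree at most $100$ with classes $I$ and $J\cup J'$, where $|I|=3m$ and $J,J'$ are disjoint sets of size $2m$, such that for every $J''\subseteq J'$ of size $m$ there is a perfect matching between $I$ and $J\cup J''$.
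\end{theorem}

\subsection{Pseudorandom hypergraph matchings}

\begin{theorem}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:EGJ}
Let $u\ge2$ and $\eta:=1/(100u^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal A$ be a $u$-graph with at most $\exp(\Delta^{\eta^2})$ edges, in which every vertex lies in at most $\Delta$ edges and every pair in at most $\Delta^{1/2}$ edges. Suppose we are given at most $\exp(\Delta^{\eta^2})$ functions $\omega\colon\mathcal A\to\mathbb R_{\ge0}$ with $\omega(\mathcal A)\ge\Delta^{3/2}\max\omega$. Then there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\eta})\omega(\mathcal A)/\Delta$ for all of them.
\end{theorem}

We need a version that leaves nothing unembedded. A \emph{choice system} consists of \emph{tasks}. Each task $s$ has a random \emph{option} $o_s$, taken from a finite set of its own, and each option uses a set of \emph{resources}. The \emph{load} of a resource is the expected number of tasks that use it. The \emph{joint load} of two resources is the expected number of tasks that use both. A \emph{solution} selects an option for every task so that no resource is used twice. For a function $\omega$ on the options, put $\ex\omega:=\sum_s\ex[\omega(o_s)]$. The next lemma combines Theorem~\ref{thm:EGJ} with a reserve, as in the nibble with reserves of~\cite{DP}.

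\begin{lemma}\label{lem:choice}
For all $D\in\mathbb N$ and $\theta\in(0,1)$ there is $\xi\in(0,\theta/4)$ such that the following holds for large $n$. Consider a choice system with at most $n^{\log n}$ options, each using at most $D$ resources. Suppose all loads are at most $1-n^{-\xi}$, all joint loads are at most $n^{-\theta}$, and every task uses every resource with probability at most $n^{-\theta}$. Let $\cW$ be a set of at most $n^{\log n}$ functions from the options to $[0,n^{-\theta}]$. Then there is a solution on which every $\omega\in\cW$ has total value $\ex\omega\pm n^{-\xi}(\ex\omega+1)$.
\end{lemma}

\begin{proof}
Choose $\xi\ll\zeta\ll\theta,1/D$. By splitting options into copies, we may assume that each option $o$ has probability $P(o)\le1/n$. We enlarge $\cW$ by some functions that are constant on the options of each task $s$. For each $\omega\in\cW$ we add the function with value $\ex[\omega(o_s)]$, and for each resource we add the probability that $o_s$ uses it.

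Reserve each resource independently with probability $\rho:=n^{-2\xi}$. If $o$ uses $j$ resources and none is reserved, let $x(o):=(1-n^{-\zeta})(1-\rho)^{-j}P(o)$. Otherwise let $x(o):=0$. A resource changes $\sum_o x(o)\omega(o)$ by at most $2n^{-\theta}$, and these effects sum to at most $2D\,\ex\omega$. So by McDiarmid's inequality we may assume that
\[
\sum_o x(o)\omega(o)=(1-n^{-\zeta})\ex\omega\pm n^{-\theta/3}(\ex\omega+1)
\]
for all $\omega$. In the same way we may assume for every task that the $x$-weights of its options sum to at most $1$, and that $o_s$ uses only reserved resources with probability at least $\rho^D/2$. The $x$-weight at a resource is at most $(1-n^{-\xi})(1-\rho)^{-D}\le1$.

Put $\Delta:=n^{\theta/4}$ and keep each option independently with probability $\Delta x(o)$. Turn each kept option into a $(D+2)$-set consisting of its task, its resources and private vertices. With high probability, the resulting hypergraph has degrees at most $\Delta+\Delta^{2/3}$ and pair degrees at most $\Delta^{1/2}$, and each $\omega$ has total value $\Delta\sum_o x(o)\omega(o)\pm\Delta n^{-\theta/3}(\ex\omega+1)$. Add $\lceil\Delta^2\rceil$ disjoint new edges, and let $\omega_0$ be $n^{-\theta}$ on these and $0$ elsewhere. Theorem~\ref{thm:EGJ}, applied to $\omega_0$ and all $\omega+\omega_0$, yields a matching on which each $\omega$ has value $\ex\omega\pm2n^{-\zeta}(\ex\omega+1)$. By the added functions, the unmatched tasks contribute at most $4n^{-\zeta}$ to each load and at most $2n^{-\zeta}(\ex\omega+1)$ to each $\ex\omega$.

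We treat the unmatched tasks in turn. For each we sample $o_s$ conditioned on using only reserved resources that have not been taken, and we stop if this event has probability below $\rho^D/4$. Thus probabilities grow by a factor of at most $4\rho^{-D}$. For a fixed task, each earlier choice blocks options of total probability at most $Dn^{-\theta}$, and the conditional expectations of these amounts sum to at most $16D\rho^{-D}n^{-\zeta}\le\rho^D/8$. By Fact~\ref{fact:mart}, with high probability we never stop, and each $\omega$ gains at most $16\rho^{-D}n^{-\zeta}(\ex\omega+1)$.
\end{proof}

\subsection{Pieces}

\begin{defin}
A \emph{piece} of a $k$-graph $H$ is given by a set of \emph{inner} vertices, one of which is called its \emph{centre} $x$. It consists of all edges of $H$ that contain an inner vertex. The other vertices of these edges are \emph{outer}. Let $L$ be the link of $x$, and let the \emph{kernel} $K$ be the set of outer vertices in $V(L)$. We require the following.
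\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $L$ has a vertex of degree one, and every edge of the piece contains $K$. Either $x$ is a leaf and the only inner vertex (a \emph{leaf piece}), or $|K|\le k-2$ and the piece contains no leaf of $H$ (a \emph{path piece}).
\item\label{F2} Every edge $f$ of the piece with $x\notin f$ has an inner vertex outside $V(L)$. After removing all such vertices, what remains of $f$ consists of outer vertices or lies in an edge of $L$.
\item\label{F3} Distinct edges have distinct sets of inner vertices, and the inner vertices induce a connected subgraph of the shadow.
\end{enumerate}
\end{defin}

Isomorphisms of pieces are required to preserve the inner vertices and the centre.

\begin{lemma}\label{lem:pieces}
A $k$-forest with $m$ edges has $\Omega(m)$ edge-disjoint isomorphic pieces of bounded size.
\end{lemma}

\begin{proof}
Join each edge to an earlier edge containing the face to which it was attached. We obtain a forest whose nodes are the edges. In it, adjacent nodes share $k-1$ vertices, and the nodes containing any given vertex form a subtree. In particular, every node of degree at most one contains a leaf.

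Let $c=c(k)>0$ be small. If at least $cm$ edges contain a leaf, we take one leaf piece in each. Otherwise, delete all nodes that contain a leaf or have degree at least three. This removes at most $2cm$ nodes and leaves at most $2cm$ paths. So there are $\Omega(m)$ disjoint paths, each with $3\cdot10^{k-1}$ nodes of degree two that contain no leaf. By the pigeonhole principle, it suffices to find a piece in each such path.

Let $h(\ell)$ be the largest size of an intersection of $\ell$ consecutive edges of the path. This function is non-increasing. Also $h(3)\le k-2$, as otherwise the middle one of three edges would contain a leaf. Hence $h(\ell)=h(10\ell)$ for some $\ell=3\cdot10^j$ with $0\le j\le k-2$. Choose consecutive edges $f_1,\dots,f_{10\ell}$ whose intersection $K$ has size $h(\ell)$. Then every vertex outside $K$ lies in fewer than $\ell$ of these edges, and they are consecutive.

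The inner vertices are those of $f_1\cup\dots\cup f_{10\ell}$ outside $f_1\cup f_{10\ell}$, and $x$ is any vertex of $f_{5\ell}\sm K$. The vertex $a_i$ of $f_i\sm f_{i-1}$ is inner for $1<i\le9\ell$, and the vertex $b_i$ of $f_i\sm f_{i+1}$ is inner for $\ell<i<10\ell$. So the piece consists of $f_2,\dots,f_{10\ell-1}$. The vertices of $V(L)\sm K$ lie only in edges $f_i$ with $3\ell\le i\le7\ell$, and these edges have no outer vertex outside $K$. In particular, $K$ is the kernel.

Let $f_p,\dots,f_q$ be the edges containing $x$, so $p<q$. Then $b_p$ has degree one in $L$, which gives~\ref{F1}. For $q<i\le7\ell$, the inner vertex $a_i$ is not in $V(L)$, and $f_i\cap V(L)\subseteq f_q\sm\{x\}$. For $i>7\ell$ we have $f_i\cap V(L)=K$. The case $i<p$ is symmetric, so~\ref{F2} holds. If $i<j$, then $b_i$ or $a_j$ is inner, or $f_i\cap f_j=K$. In each case the two edges have different inner vertices. Finally, $a_i$ and $b_{i+1}$ are not leaves, so they lie in $f_i\cap f_{i+1}$ for $2\le i\le10\ell-2$, and one of them is inner. This gives~\ref{F3}.
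\end{proof}

\section{Approximate packings}\label{sec:approx}

From here until the end of Section~\ref{sec:main}, we work in the setting of Theorem~\ref{thm:main} and write $V:=V(G)$.

\subsection{The setup}

Let $D=t$ be large in terms of $k$ and $\alpha$; it will exceed the sizes of all bounded configurations below. Let $C$ be much larger than $D$ and than all implicit constants. Let $\xi$ be given by Lemma~\ref{lem:choice} for $\theta=\alpha/3$. Put $\gamma:=\xi/C^{9}$ and
\[
\eps_1:=n^{-\gamma},\qquad \eps_{i+1}:=\eps_i^C\quad(i\in[8]),\qquad \delta:=\eps_9,\qquad \eps:=n^{-\xi/2}=\delta^{C/2}.
\]
Thus $\eps_{i+1}\eps_i^{-O(1)}\le\eps_{i+1}^{2/3}$ and $\delta^{-O(1)}\le n^{\alpha/12}$. All our choice systems have $n^{O(1)}$ options, each using at most $D$ resources. Lemma~\ref{lem:choice} with $\theta=\gamma/4$ shows that
\begin{equation}\label{eq:sparse}
\text{such a system has a solution if all its loads are $O(\eps_1^{1/2})$.}
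\end{equation}

\subsubsection*{Guests}
Add single edges to $\cH$ until $\sum_H e(H)=e(G)$, and delete isolated vertices. Repeatedly replace two members on at most $n/3$ vertices by their disjoint union, doing so separately for the trees in~(ii) and for the other members. We call the resulting $k$-graphs \emph{guests}. Each has $O(n)$ edges and all but two have $\Omega(n)$ edges, so there are $O(n^{k-1})$ guests.

By Lemma~\ref{lem:pieces}, there are $\Omega(n^{k-1})$ \emph{absorbing} guests, which are $k$-forests on at most $(1-\alpha)n$ vertices and have $\Omega(n)$ edge-disjoint pieces of one common type. We identify each of these pieces with a fixed model with centre $x$, link $L$ and kernel $K$, and put $d:=e(L)$. We speak of the \emph{leaf case} or the \emph{path case} according to the type. Choose disjoint families $\cF_1,\cF_3,\cF_7$, where $\cF_i$ contains $\lceil\eps_in\rceil$ of these pieces from every absorbing guest, and let $e(\cF_i)$ be the total number of their edges. In the path case, we also choose one \emph{spare leaf} in every absorbing guest.

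A guest $H$ is \emph{large} if it has more than $(1-\alpha)n$ vertices. It then has $\Omega(n)$ vertices of bounded degree. So we can choose a set $X_*^H$ of $s:=\lceil\eps_3n\rceil$ vertices of the same bounded degree $d_H\ge1$, no two of which are neighbours. We then add isolated vertices until $H$ has exactly $n$ vertices.

The inner vertices of the chosen pieces, the spare leaves and the vertices in the sets $X_*^H$ are \emph{deferred}. All other vertices are \emph{main}.

\subsubsection*{Layers}
Take the shadow of a guest $H$ on its main vertices. Add a clique on the outer vertices of each chosen piece, and on the neighbours of each other deferred vertex. This graph has bounded tree-width. Indeed, by~\ref{F3} we may replace each deferred vertex by the corresponding clique in all bags of a tree-decomposition of $H$.

Apply Theorem~\ref{thm:Bod} to this graph. Write $y\prec z$ if the top bag containing $y$ is an ancestor of the top bag containing $z$, breaking ties within a bag by a fixed order. Then adjacent vertices are comparable. The predecessors of a vertex form a chain of length $O(\log n)$, and boundedly many of them are its neighbours. A main vertex is \emph{early} if it equals or precedes a main neighbour of a deferred vertex. There are $O(\eps_1n\log n)$ early vertices in a guest, and $O(\eps_3n\log n)$ in a large guest.

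Fix a sufficiently large even $r=O(\log n)$. A main vertex with $j-1$ predecessors is put into the \emph{layer} $X_j^H$ if it is early, and into $X_{r/2+j}^H$ otherwise. We order the vertices by layers, with the deferred vertices last. A \emph{back edge} of $y$ is an edge whose last vertex is $y$, and $N^-(y)$ is the set of the other vertices of these edges. Each vertex has boundedly many back edges. Let $e_j$ be the number of back edges of vertices in layer $j$, summed over all guests.

\subsubsection*{Slices and lists}
Split $G$ into \emph{slices} by putting each edge independently into the slice $\Gamma$ with probability $p(\Gamma)/p$. The slices and their \emph{densities} $p(\Gamma)$ are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c|c}
$G_j$ $(j\in[r])$ & $G_*$ & $A_2,\ A_4,\ A_5$ & $A_6$ & $Z_6,\ Z_8$ & $Y$\\ \hline
$(1+\delta)e_j/\binom nk+\delta$ & $\eps_2$ & $\eps_2,\ \eps_4,\ \eps_5$ & $5\eps_6$ & $\eps_6,\ \eps_8$ & the rest
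\end{tabular}
\end{center}
Since $e(G)=(1\pm2n^{-\alpha})p\binom nk$, we have
\begin{equation}\label{eq:pY}
p(Y)=e(\cF_1)\Big/\binom nk\pm O(\eps_2)=\Theta(\eps_1).
\end{equation}
In each edge of $G_*$ we choose a uniformly random vertex, its \emph{tip}. Put $\pi:=\eps_2/k$.

For each guest $H$, we independently put each vertex of $V$ into at most one \emph{list}; the probability of a list is its \emph{density}. There is a list $V_j^H$ of density $(1+\delta)|X_j^H|/n+\delta$ for each $j\in[r]$. An absorbing guest also has lists $W_0^H,W_1^H,W_3^H,W_7^H$ of density $\alpha/5$. For a large guest, all remaining vertices form a list $W_*^H$, of density $s/n-O(r\delta)$. We also regard $V$ as a list of density $1$.

All densities are at least $\delta$. By Chernoff's inequality, the following holds with high probability. For every list $W$ of density $q$, all distinct faces $S_1,\dots,S_m$ with $m\le D$ and all slices $\Gamma_1,\dots,\Gamma_m$,
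\begin{equation}\label{eq:typ}
|\{v\in W\colon S_i+v\in\Gamma_i\text{ for all }i\}|=(1\pm2n^{-\alpha})\,qn\prod_ip(\Gamma_i).
\end{equation}
If $\Gamma_i=G_*$, we may also prescribe the tip to be $v$ or a given vertex of $S_i$, and then $\pi$ replaces $p(\Gamma_i)$.

Suppose that all but $u$ vertices of a bounded $k$-graph $J$ are mapped injectively into $V$, and that each edge has an unmapped vertex. Applying~\eqref{eq:typ} one vertex at a time, we see that there are
\begin{equation}\label{eq:ext}
(1\pm O(n^{-\alpha}))\,p(\Gamma)^{e(J)}(qn)^u
\end{equation}
extensions to an embedding of $J$ into $\Gamma$ that map these $u$ vertices into $W$.

\subsection{Approximate Packing Lemma}

Suppose $\phi$ embeds the main vertices of all guests. An \emph{embedding of a piece} in $\cF_i$ of a guest $H$ will always extend $\phi$ and map the inner vertices into $W_i^H$. Its resources are the images of its edges and the pairs $(H,v)$ for which $v$ is the image of an inner vertex. For a large guest $H$, let $U_H$ be the set of the $s$ vertices of $V$ that $\phi$ does not use for $H$. We call $v\in U_H$ \emph{suitable} for $y\in X_*^H$ if $\phi(\sigma)+v$ is an edge of $G_*$ with tip $v$ for every $\sigma$ in the link of $y$.

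\begin{lemma}[Approximate Packing Lemma]\label{lem:approx}
There are slices and lists satisfying~\eqref{eq:typ}, and a packing $\phi$ of the subgraphs of the guests induced by their main vertices, which maps $X_j^H$ into $V_j^H$ and the back edges of its vertices into $G_j$, such that the following hold.
\begin{enumerate}[label=\rm(P\arabic*)]
\item\label{P1} The unused edges of $G_1\cup\dots\cup G_r$ have codegree $O(r\delta n)$.
\item\label{P2} Let $\tau$ be a set of outer vertices in an edge of the model, let $a\colon\tau\to V$ be injective, and let $Q\subseteq V\sm a(\tau)$ have size at most $D$. For $i\in\{1,3,7\}$, there are $\Theta(\eps_in^{k-|\tau|})$ pieces in $\cF_i$ with $\phi|_\tau=a$ whose guest $H$ satisfies $Q\subseteq W_i^H$.
\item\label{P3} If every piece in $\cF_1$ chooses a uniformly random embedding into $Y$, then each edge of $Y$ has load $1\pm\eps_2^{2/3}$ and each pair $(H,v)$ has load $O(\eps_1)$.
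\item\label{P4} In the leaf case, let $H$ be absorbing, $i\in\{1,3,7\}$ and $v\in W_i^H$. Then $\phi(K)+v$ is an unused edge of $G$ for at most $\eps_1^{1/2}\eps_in$ pieces of $H$ in $\cF_i$.
\item\label{P5} In the path case, each face is the image $S$ of the link of at most $n^{1/2}$ spare leaves. For all distinct $v,w\in V$, there are $\Omega(\eps_5^2n^{k-1})$ spare leaves with $S+v,S+w\in A_5$ whose guest $H$ satisfies $v,w\in W_0^H$.
\item\label{P6} If $H$ is large, every $v\in U_H$ is suitable for at least $\pi^{d_H}s/2$ vertices of $X_*^H$. For every face $S$ and $v\in V$, there are at most $\eps_3^{1/2}s$ pairs $(H,y)$ with $y\in X_*^H$ and $v\in U_H$ such that $S$ belongs to the image of the link of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In round $j$ we embed layer $j$ of all guests. We say that an edge $f$ is \emph{placed correctly} if it is mapped into $G_j$ when its last vertex is in layer $j$, into $Y$ when it belongs to a piece in $\cF_1$, and into $G_*$ with its last vertex at the tip when it meets $X_*^H$. Let $p_f$ be $p(G_j)$, $p(Y)$ or $\pi$, respectively. In the same three cases, the \emph{list} $W_y$ of a vertex $y$ is $V_j^H$, $W_1^H$ or $V$, and $q_y$ is its density. The other deferred vertices play no role in this proof. The \emph{candidates} for $u\in X_j^H$ are the vertices of $V_j^H$ at which all back edges of $u$ would be placed correctly. Their number is given by~\eqref{eq:typ} and is at least $\delta^{O(1)}n$.

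\step{1}{Weights}
A \emph{term} is a triple $(H,\tau,a)$, where $\tau$ lies in an edge of $H$ or in $N^-(y)$ for a main vertex $y$, and $a\colon\tau\to V$ is injective. The main vertices of $\tau\cup\bigcup_{y\in\tau}N^-(y)$ form a chain, so they lie in distinct layers.

After round $j$, let $\tau'$ be the unembedded part of $\tau$. The \emph{weight} $w_j$ of the term is $0$ if $\phi$ and $a$ disagree somewhere. Otherwise,
\[
w_j:=\prod_{y\in\tau'}\frac{\ind[a(y)\in W_y]}{q_yn}\ \prod_f\frac{\ind[\phi\cup a\text{ places $f$ correctly}]}{p_f},
\]
where $f$ ranges over the back edges of vertices of $\tau'$ on which $\phi\cup a$ is fully defined. Note that $w_j\le\delta^{-O(1)}n^{-|\tau'|}$. As the lists are disjoint, $\phi\cup a$ is injective if $w_j>0$. The only exception will be terms with $\tau=\{y\}\subseteq X_*^H$, and we stop following these once $H$ uses $a(y)$.

A term is \emph{active} in round $j$ if some $u\in X_j^H$ lies in $\tau$ or in one of the edges $f$ in the formula for $w_j$. For an inactive term $w_j=w_{j-1}$. For an active term $u$ is unique, so $w_j$ is determined by $\phi(u)$. We claim that if $\phi(u)$ is a uniformly random candidate, then
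\begin{equation}\label{eq:mart}
\ex[w_j]=(1\pm5n^{-\alpha})w_{j-1}.
\end{equation}
If $u\in\tau$, then by~\eqref{eq:typ} the factors of $w_{j-1}$ for $u$ and its back edges multiply to $(1\pm2n^{-\alpha})\pr[\phi(u)=a(u)]$. On this event, $w_j$ is the product of the other factors. If $u\notin\tau$, then $w_j$ has new factors for some edges $f\ni u$. The faces $f\sm\{u\}$ of these edges and of the back edges of $u$ are all distinct, and so are their images. By~\eqref{eq:typ}, the product of the new factors has mean $1\pm5n^{-\alpha}$. This proves~\eqref{eq:mart}.

\step{2}{Tests}
A \emph{test} is a non-negative combination of terms, and its \emph{value} is the same combination of their weights. We use the following tests, with coefficient $1$ unless stated otherwise.
\begin{enumerate}[label=(\alph*)]
\item For $e\in G_j$, take all $(H,f,a)$ where $f$ is an edge with last vertex in layer $j$ and $a(f)=e$. Do the same for $e\in Y$ and the edges of the pieces in $\cF_1$.
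\item For $v\in V_j^H$, take all $(H,\{y\},y\mapsto v)$ with $y\in X_j^H$. Do the same for $v\in W_1^H$ and the inner vertices of the pieces of $H$ in $\cF_1$, and for $v\in V$ and the vertices of $X_*^H$.
\item For a face $S$ and $w\notin S$, consider all back edges $\sigma+y$ of main vertices $y$ and all $z\in N^-(y)\sm\sigma$. For each, take the terms $(H,\sigma+z,a)$ with $a(\sigma)=S$ and $a(z)=w$, with coefficient $n^{\alpha/2-1}$.
\item For $i,\tau,a,Q$ as in~\ref{P2}, take $(H,\tau,a)$ for each piece in $\cF_i$ with $Q\subseteq W_i^H$, with coefficient $n^{|\tau|-k}$.
\item For a face $S$, take all terms mapping the link of a spare leaf onto $S$, with coefficient $n^{-1/2}$.
\item For a face $S$ and $v\notin S$, consider all $y\in X_*^H$ in all large guests. For each, take the terms mapping a face of the link of $y$ onto $S$, with coefficient $\kappa(H,v)/n$. Here $\kappa(H,v):=5\delta/q$ if $v$ lies in a list $V_j^H$ of density $q$ with $j>r/2$, and $\kappa(H,v):=1$ otherwise.
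\end{enumerate}
The tests in (a) and (b) for layer $j$ are followed only until round $j-1$.

We compute the initial values. In (c) and (e) they are $o(1)$. In (b) they are $|X_j^H|/(qn)$, where $q$ is the density of $V_j^H$, and $O(\eps_1)$ and $s/n$, respectively. In (a), (d) and (f), given the slices, the guests make independent contributions of size at most $\delta^{-O(1)}n^{1-k}$. So we can fix slices and lists satisfying~\eqref{eq:typ} for which these values are within $n^{-1/2}$ of their means. Up to an error $O(1/n)$, the means in (a) are $e_j/(p(G_j)\binom nk)$ and, by~\eqref{eq:pY}, $1\pm O(\eps_2/\eps_1)$. The means in (d) are $\Theta(\eps_i)$. Those in (f) are $O(\eps_3^2\log n)$, since $\kappa(H,v)$ has mean $O(\eps_3\log n)$.

\step{3}{One round}
We show inductively that each round changes the value $w$ of a test by at most $2n^{-\xi}(w+1)$. As $r=O(\log n)$, all values then stay within $\eps$ of their initial values.

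The tasks of round $j$ are the vertices $u\in X_j^H$, and each chooses a uniformly random candidate $v$. The resources are $(H,v)$ and the images of the back edges of $u$. As in Step~1, the loads are the current values of the tests (a) and (b), up to a factor $1\pm3n^{-\alpha}$. So the load of a resource whose slice or list has density $q$ satisfies
\begin{equation}\label{eq:load}
1-3\delta/q\le\text{load}\le1-\delta/2.
\end{equation}
A task uses a given resource with probability at most $\delta^{-O(1)}/n$. By the codegree bound, the joint load of $(H,v)$ and an edge is at most $\delta^{-O(1)}n^{-\alpha}$. If an option uses two edges $e,e'$, then $v\in e\cap e'$. For each such $v$, test (c) shows that at most $n^{1-\alpha/2}$ tasks can use both edges. Hence all joint loads are at most $n^{-\alpha/3}$.

For each test, let $\omega$ assign to the option $u\mapsto v$ the resulting value of the terms that are active at $u$. We check that $\omega\le n^{-\alpha/3}$. A guest contributes $O(n)$ terms to a test.
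\begin{itemize}
\item In (a), (d) and (f), a term contributes at most $\delta^{-O(1)}n^{-2}$ unless $k-1$ of its vertices are embedded. In the latter case it contributes at most $\delta^{-O(1)}/n$, and by the codegree bound only $O(n^{1-\alpha})$ such terms are non-zero.
\item In (c), the fully embedded terms contribute $O(n^{-\alpha/2})$ for the same reason, and the others contribute at most $\delta^{-O(1)}n^{\alpha/2-1}$ in total.
\item In (e), a guest has boundedly many terms.
\item In (b), a term $\{y\}$ is active at $u$ only if $y$ forms an edge with a face whose last vertex is $u$. There are boundedly many such faces in edges of $H$. So there are $O(n^{1-\alpha})$ active terms, each of weight at most $\delta^{-O(1)}/n$.
\end{itemize}
Now Lemma~\ref{lem:choice} embeds layer $j$, and together with~\eqref{eq:mart} it gives the claimed bound on the changes. In this application we also include the $n^{O(1)}$ functions described in the next step.

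\step{4}{Checking \ref{P1}--\ref{P6}}
Test (d) gives~\ref{P2}, test (e) gives the first part of~\ref{P5}, and test (b) gives the first part of~\ref{P6}. For a term within a piece in $\cF_1$, formula~\eqref{eq:ext} shows that a uniformly random embedding into $Y$ agrees with $a$ with probability $(1\pm O(n^{-\alpha}))w_r$. Hence tests (a) and (b) give~\ref{P3}.

For the second part of~\ref{P5}, we may assume by Chernoff's inequality that $v,w\in W_0^H$ for $\Omega(n^{k-1})$ absorbing guests. In such a guest, let $u$ be the last neighbour of the spare leaf. Give value $n^{1-k}$ to the options of $u$ that result in $S+v,S+w\in A_5$. By~\eqref{eq:typ} they have total probability $(1\pm o(1))\eps_5^2$. Summing over the rounds gives the claim.

Let $g$ be a function on the resources of round $j$ with values in $[0,n^{-\alpha}]$, known before that round. Assign to each option the $g$-value of its resources. Then Lemma~\ref{lem:choice} and~\eqref{eq:load} give
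\begin{equation}\label{eq:unused}
\sum_{R\text{ unused}}g(R)\le\sum_Rg(R)\,\frac{5\delta}{q_R}+\eps,
\end{equation}
where $q_R$ is the density of the slice or list of $R$. Taking $g=1/n$ on the edges containing a given face, and $g=0$ elsewhere, proves~\ref{P1}.

All main neighbours of deferred vertices are embedded after round $r/2$. For the second part of~\ref{P6} we may assume $v\notin S$. In each round $j>r/2$, let $n\cdot g(H,v)$ count the vertices $y\in X_*^H$ whose link contains a face mapped to $S$. By~\eqref{eq:unused}, the number of pairs to be bounded is at most $r\eps n$ plus $n$ times the value of test (f). This is $O(\eps_3^2n\log n)\le\eps_3^{1/2}s$.

For~\ref{P4}, let $\kappa(e):=5\delta/p(G_j)$ if $e\in G_j$ with $j>r/2$, let $\kappa(e):=1$ for the other edges of $G$, and let $\kappa(e):=0$ for $e\notin G$. For each piece in question, give each option of the last vertex of $K$ the resulting value $\kappa(\phi(K)+v)/n$. Summed over the pieces, an option has value $O(n^{-\alpha})$. By~\eqref{eq:typ}, the expected value of $\kappa(\phi(K)+v)$ is $O(\eps_1\log n)$. So after round $r/2$ the numbers $\kappa(\phi(K)+v)$ sum to $O(\eps_1\eps_in\log n)$. Now~\ref{P4} follows from~\eqref{eq:unused} for the later rounds, where $n\cdot g(e)$ counts the pieces in question with $\phi(K)+v=e$.
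\end{proof}

We fix the slices, the lists and $\phi$ from now on.

\subsection{Completing the large guests}

\begin{lemma}\label{lem:large}
We can extend $\phi$ to all sets $X_*^H$ using pairwise distinct edges of $G_*$.
\end{lemma}

\begin{proof}
Let $H$ be large and put $\rho:=\pi^{d_H}$. Join each $y\in X_*^H$ to its suitable vertices in $U_H$, and call this bipartite graph $B_H$. The list $W_*^H\subseteq U_H$ has at least $(1-\delta^{1/2})s$ vertices. So $B_H$ has minimum degree at least $\rho s/2$, by~\eqref{eq:typ} and~\ref{P6}. Each $y$ has $(1\pm5n^{-\alpha})\rho|W_*^H|$ neighbours in $W_*^H$. Two vertices have $(1\pm5n^{-\alpha})\rho^2|W_*^H|$ common neighbours there, unless their links share a face, which happens for $O(n^{2-\alpha})$ pairs. By the Cauchy--Schwarz inequality, any $X'\subseteq X_*^H$ and $U'\subseteq W_*^H$ span $\rho|X'||U'|\pm O(n^{2-\alpha/2})$ edges.

Let $\Delta:=\lfloor\pi^{2D}s/100\rfloor$. We claim that $B_H$ has a perfect matching after the deletion of any subgraph of maximum degree at most $2\Delta$. Otherwise Hall's theorem gives sets $X',U'$ with $|X'|+|U'|>s$ and no remaining edge between them. By the minimum degree, both have size at least $\rho s/3$. So they span at least $\rho^2s|X'|/5>2\Delta|X'|$ edges of $B_H$, a contradiction.

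Treat the large guests in turn. Call an edge of $B_H$ \emph{blocked} if it would need an edge of $G_*$ that is already taken, and stop if the blocked edges have maximum degree above $\Delta$. Otherwise there are $\Delta$ disjoint perfect matchings of unblocked edges, and we use a uniformly random one.

By~\ref{P6}, for an edge $S+v$ with tip $v$ the conditional probabilities of being taken sum to at most $\eps_3^{1/2}s/\Delta$. Fix a vertex of some $B_H$. Each earlier guest blocks $O(n^{1-\alpha})$ edges at this vertex, and the conditional expectations of these numbers sum to at most $D\eps_3^{1/2}s^2/\Delta\le\Delta/2$. By Fact~\ref{fact:mart}, with high probability we never stop.
\end{proof}

\section{Absorption}

\subsection{Slots}

We first record a consequence of~\eqref{eq:ext}.

\begin{fact}\label{fact:rooted}
Suppose each task is a bounded $k$-graph some of whose vertices, the \emph{roots}, are distinct vertices of $V$, and no edge consists of roots only. Each task chooses a uniformly random embedding into a slice $\Gamma$ that fixes its roots. Suppose that for all $j<k$, each $j$-set is the set of roots of an edge in at most $\theta n^{k-j}$ tasks. Then every edge of $\Gamma$ has load at most $\theta p(\Gamma)^{-O(1)}$.
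\end{fact}

Indeed, an edge with $j$ roots has a given image with probability at most $p(\Gamma)^{-O(1)}n^{j-k}$. (We apply this only to slices of density $o(1)$.)

For an injection $\psi$ defined on $V(L)$ and a vertex $v$ outside its image, the \emph{cone} with \emph{apex} $v$ is $C(\psi,v):=\{\psi(\sigma)+v\colon\sigma\in L\}$. A \emph{slot} is a pair $(\psi,T)$, where $T$ is a bounded non-empty set of apexes. Its cones are the $C(\psi,v)$ with $v\in T$.

Let $i\in\{1,3,7\}$ and let $\Gamma$ be one of $Y,A_2,Z_6$. A \emph{realisation} of a slot in $(\cF_i,\Gamma)$ consists of a piece in $\cF_i$ with $\phi|_K=\psi|_K$, and an injective map on all its vertices except $x$ that agrees with $\phi$ and $\psi$ and avoids $T$. We require that $T$ and the images of the inner vertices lie in the list $W_i^H$ of its guest, and that all edges not containing $x$ are mapped into $\Gamma$. We remain free to map $x$ to any vertex of $T$, and thereby to cover any one cone of the slot. The resources of a realisation are the piece, the images of the edges not containing $x$, and the pairs $(H,v)$ where $v$ lies in $T$ or is the image of an inner vertex.

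Put $h:=|K|$ and $l:=|V(L)|$, and let $b$ be the number of inner vertices outside $V(L)+x$. By~\ref{P2}, \ref{F2} and~\eqref{eq:ext}, every slot has
\begin{equation}\label{eq:real}
\text{at least }p(\Gamma)^{O(1)}\eps_in^{k-h+b}\text{ realisations, and $\Theta(\eps_in)$ in the leaf case.}
\end{equation}

A family of slots with non-negative weights is \emph{$\theta$-sparse} if all its cones consist of edges of $G$ that are not used in Lemma~\ref{lem:approx}, each edge lies in cones of total weight $O(1)$, and each face lies in edges of cones of total weight at most $\theta n$.

\begin{lemma}\label{lem:real}
Suppose each slot of a $\theta$-sparse family chooses a uniformly random realisation in $(\cF_i,\Gamma)$, and count loads with the weights of the slots. Then each piece and each edge has load at most $\lambda:=\theta\eps_i^{-1}p(\Gamma)^{-O(1)}$, and each pair $(H,v)$ has load at most $\lambda+O(\eps_1^{1/2})$.
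\end{lemma}

\begin{proof}
For $j<k$, the slots with a given $j$-set in an edge of a cone have weight at most $\theta n^{k-j}$. In particular, the slots that match the kernel of a given piece have weight at most $\theta n^{k-h}$. By~\eqref{eq:real}, the piece has load at most $\lambda$. If we also prescribe the images of $j$ of its inner vertices outside $V(L)+x$, the bound becomes $\lambda n^{-j}$. We allow the exponent in $\lambda$ to increase in what follows.

Fix $e\in\Gamma$ and an edge $f\not\ni x$ of the model, and let $\tau$ be the set of vertices of $f$ that are outer or in $V(L)$. If $\tau$ consists of outer vertices, then by~\ref{P2} there are $O(n^{k-|\tau|})$ pieces with $\phi(\tau)\subseteq e$. Each maps $f$ to $e$ with weight $O(\lambda n^{|\tau|-k})$. Otherwise $\tau$ lies in an edge of $L$, by~\ref{F2}. Then the slots with $\psi(\tau)\subseteq e$ have weight $O(\theta n^{k-|\tau|})$, and by~\ref{P2} and~\eqref{eq:real} each maps $f$ to $e$ with probability at most $p(\Gamma)^{-O(1)}n^{|\tau|-k}$. This bounds the load of $e$.

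Now fix $(H,v)$. The guest has $O(\eps_in)$ pieces in $\cF_i$, so the inner vertices outside $V(L)+x$ contribute $O(\lambda)$. In all other uses of $(H,v)$, the set $\phi(K)+v$ lies in an edge of a cone, by~\ref{F1}. In the path case $h+1<k$, so for each piece such slots have weight at most $\theta n^{k-h-1}$, and the total is again $O(\lambda)$. In the leaf case, by~\ref{P4} only $\eps_1^{1/2}\eps_in$ pieces are relevant. By~\eqref{eq:real}, each contributes $O(1/(\eps_in))$.
\end{proof}

\begin{cor}\label{cor:real}
Let $(i,\Gamma)$ be $(3,A_2)$ or $(7,Z_6)$, and consider an $O(\eps_{i+1})$-sparse family of slots of weight one. We can realise all these slots in $(\cF_i,\Gamma)$ and embed all remaining pieces of $\cF_i$ into $\Gamma$, without using any resource twice.
\end{cor}

\begin{proof}
Take one task for each slot, as in Lemma~\ref{lem:real}. For each piece in $\cF_i$, add a task that chooses a uniformly random embedding into $\Gamma$; the piece itself is not a resource of this task. By~\ref{P2} and~\eqref{eq:ext}, these tasks add at most $\eps_i\eps_{i-1}^{-O(1)}$ to each load. Apply~\eqref{eq:sparse}, and discard the embeddings of the pieces that realise slots.
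\end{proof}

\subsection{Switchers}

In this subsection we work with abstract $k$-graphs and may introduce new vertices at will. A \emph{move} is a vector $C(\psi,v)-C(\psi,w)$ with $v\ne w$. A \emph{wire} is a vector
\[
\langle S;v,w\rangle:=(S+v)-(S+w),
\]
where $S$ is a face and $v,w\notin S$ are distinct. Thus a move is a sum of $d$ wires whose faces form a copy of $L$. We use two constructions.

\subsubsection*{Transport}
Suppose the faces $S,S'$ avoid $v,w$ and differ in one vertex. By~\ref{F1}, there is a copy $\psi$ of $L$ that has $S$ as an edge, in which the vertex of $S\sm S'$ has degree one and all vertices outside $S$ are new. Replacing this vertex gives a copy $\psi'$ that has $S'$ in place of $S$. Then
\[
\langle S;v,w\rangle-\langle S';v,w\rangle=\big(C(\psi,v)-C(\psi,w)\big)+\big(C(\psi',w)-C(\psi',v)\big).
\]
If $S$ and $S'$ are disjoint, we pass from $S$ to a face of new vertices and from there to $S'$, changing one vertex at a time, and add up these identities. This writes $\langle S;v,w\rangle-\langle S';v,w\rangle$ as a sum of $4(k-1)$ moves, which we call a \emph{transport}. In it, each of the four edges of the two wires occurs once. Every other edge contains a new vertex and occurs exactly once with each sign, and its old vertices lie in one of those four edges.

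\subsubsection*{Interpolation}
Given edges $e=\{v_1,\dots,v_k\}$ and $e'=\{v_1',\dots,v_k'\}$, take new vertices $w_1,\dots,w_k$. Replace $v_1,\dots,v_k$ in turn by $w_1,\dots,w_k$, and then these in turn by $v_1',\dots,v_k'$. This writes $e-e'$ as a sum of $2k$ wires. The intermediate edges are distinct, each contains a new vertex, and the old vertices of each lie in $e$ or in $e'$.

\medskip
We call $k$-graphs \emph{congruent} if they have the same number of edges and every vertex has the same degree modulo $d$ in all of them. The two cones of a move are congruent.

\begin{lemma}\label{lem:switch}
Let $P_1,\dots,P_m$ be boundedly many congruent $k$-graphs of bounded size. There are a bounded $k$-graph $B$ and boundedly many slots, all of whose cones lie in $B\cup P_1\cup\dots\cup P_m$, such that
\begin{enumerate}[label=\rm(\roman*)]
\item every edge of $B$ has a new vertex, and its old vertices lie in one edge of $P_1\cup\dots\cup P_m$;
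\item for each $i\in[m]$, we can partition $B\cup P_i$ by choosing one cone of each slot.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider two edge-disjoint congruent $k$-graphs $P,Q$. Pair up their edges and interpolate, so that $P-Q$ is a sum of wires. Let $z$ be a new vertex. Transport each of these wires $\langle S;v,w\rangle$ to a face $S'$ of new vertices of its own, and write
\[
\langle S';v,w\rangle=\langle S';v,z\rangle-\langle S';w,z\rangle .
\]
For each vertex $v$, the number of wires $\langle\,\cdot\,;v,z\rangle$ with a positive sign minus the number with a negative sign equals $\deg_P(v)-\deg_Q(v)$. This is divisible by $d$. Two such wires of opposite signs sum to a transport. After cancelling as many pairs as possible, split the remaining wires for $v$ into groups of $d$. Transport the wires of each group to the $d$ faces of a new copy of $L$, where they sum to a move.

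We have written $P-Q$ as a sum of boundedly many moves. In this sum each edge of $P$ occurs once, positively, and each edge of $Q$ occurs once, negatively. Every other edge that occurs does so exactly once with each sign. Let $B$ be the set of these other edges, and regard each move as a slot with two apexes. The positive cones partition $B\cup P$, the negative cones partition $B\cup Q$, and~(i) holds by construction.

In the general case, extend each $e\in P_1$ by new vertices to a cone $C(\psi_e,v_e)$, and let $W$ be the set of added edges. Take new vertices $z_{e,1},\dots,z_{e,m}$ and put $Q_i:=\bigcup_{e\in P_1}C(\psi_e,z_{e,i})$. Then $Q_i$ is congruent to $P_1\cup W$, and hence to $P_i\cup W$. Apply the first part to $P_i\cup W$ and $Q_i$, obtaining $B_i$ and a family of slots. Add the slots $(\psi_e,\{z_{e,1},\dots,z_{e,m}\})$ and let $B:=W\cup\bigcup_i(B_i\cup Q_i)$. Then~(i) holds. To partition $B\cup P_i$, let the added slots cover $Q_i$, let the $i$th family cover $B_i\cup P_i\cup W$, and let the $j$th family cover $B_j\cup Q_j$ for each $j\ne i$.
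\end{proof}

Over the reals no congruence is needed.

\begin{lemma}\label{lem:frac}
For disjoint edges $e,e'$, the vector $e-e'$ is a combination of boundedly many moves with bounded real coefficients. Every edge in these moves other than $e$ and $e'$ contains a new vertex, and no move involves vertices of both $e$ and $e'$.
\end{lemma}

\begin{proof}
Interpolate between $e$ and $e'$. For each resulting wire, take a copy $\psi$ of $L$ on new vertices. Then
\[
d\,\langle S;v,w\rangle=C(\psi,v)-C(\psi,w)+\sum_{\sigma\in L}\big(\langle S;v,w\rangle-\langle\psi(\sigma);v,w\rangle\big),
\]
and each term of the last sum is a transport.
\end{proof}

\subsection{The absorber}

Let $Z:=Z_6\cup Z_8$ be the \emph{reserve}.

\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
For every integer $m$ with $|Z|/2\le m\le|Z|$, there is a set $A\subseteq A_2\cup A_4\cup A_5\cup A_6$ with the following property. For every $Z'\subseteq Z$ of size $m$, we can extend $\phi$ to the pieces in $\cF_3$ and the spare leaves, injectively on each guest and using the lists $W_3^H$ and $W_0^H$, so that their edges partition $A\cup Z'$.
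\end{lemma}

\begin{proof}
We first design a network of \emph{nodes}. Each node has boundedly many \emph{states}, which are congruent $k$-graphs of bounded size. Afterwards we replace the nodes by switchers.

\step{1}{The network}
Take the graph from Theorem~\ref{thm:Mont}. Identify $J$ with a set of $2m$ edges of $A_6$, identify a subset of $J'$ with $Z$, and delete the rest of $J'$. The elements of $I$ are nodes, called \emph{selectors}. Choose $\lceil\eps_6^{1/2}n\rceil$ vertices of $V$ and distribute them as evenly as possible among the selectors, so that each selector has one \emph{reference vertex}.

A \emph{$(v,w)$-token} is a pair of edges $S+v$ and $S+w$, which we call its \emph{$v$-side} and its \emph{$w$-side}. We choose the faces $S$ in Step~2, so that all these edges are distinct and lie in $A_5$.

Consider a selector with reference vertex $w$ and neighbours $e_1,\dots,e_u\in J\cup Z$. For each $i\in[u]$ and each $v\in e_i\sm\{w\}$, create a $(v,w)$-token of index $i$. The $i$th state of the selector consists of $e_i$, the $w$-sides of its tokens of index $i$, and the opposite sides of all its other tokens. Taking the $w$-sides cancels the contribution of $e_i$ to the degrees of its vertices and moves it to $w$. So all states have the same size and the same vertex degrees.

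Next, for each ordered pair $(v,w)$, list the $(v,w)$-tokens of all selectors, and create one node for each, called a \emph{counter}. Each counter is given $d-1$ new $(v,w)$-tokens as its \emph{output}. Its \emph{input} consists of its selector token and the output of the previous counter in the list, if there is one. A state of a counter consists of one side of each input and output token, such that the number of $v$-sides is divisible by $d$. These states are congruent. Moreover,
\begin{equation}\label{eq:counter}
\text{every choice of sides for the input of a counter extends to a state.}
\end{equation}
The output tokens of the last counter in each list are \emph{final}. There are $O(\eps_6^{1/2}n^2)$ final tokens, and none in the leaf case, where $d=1$.

\step{2}{Choosing the tokens}
Each token is a task whose resources include its two edges. A token that is not final chooses a uniformly random face $S$ with $S+v,S+w\in A_5$. Each vertex plays the role of $v$ or $w$ in $O(\eps_6^{1/2}n^{k-1})$ tokens. By Fact~\ref{fact:rooted}, these tasks cause loads of at most $\eps_6^{1/2}\eps_5^{-O(1)}$.

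A final token chooses uniformly one of the spare leaves given by~\ref{P5}, and takes the image of its link as $S$. The spare leaf is an additional resource. As $k\ge3$, its load is $O(\eps_6^{1/2}n^2)/\Omega(\eps_5^2n^{k-1})=O(\eps_6^{1/2}\eps_5^{-2})$. Each vertex plays the role of $v$ or $w$ in $O(n)$ final tokens. So by~\ref{P5}, these tasks add $O(n\cdot n^{1/2}/(\eps_5^2n^{k-1}))$ to the load of an edge.

Finally, each spare leaf is a task that chooses a uniformly random \emph{default edge} $S+v\in A_5$ with $v\in W_0^H$, where $S$ is the image of its link. This edge is its only resource, and these tasks add $O(\eps_5^{-1}n^{-1/2})$ to each load. By~\eqref{eq:sparse} there is a solution. We embed each spare leaf that is not chosen by a final token on its default edge.

\step{3}{Replacing the nodes by switchers}
Apply Lemma~\ref{lem:switch} to the states of every node. All states lie in $A_5\cup A_6\cup Z$, which has codegree $O(\eps_5n)$, and each edge occurs in states of at most $100$ nodes. By Lemma~\ref{lem:switch}(i), Fact~\ref{fact:rooted} with $\theta=O(\eps_5)$ and~\eqref{eq:sparse}, we can embed all the $k$-graphs $B$ edge-disjointly into $A_4$. The images of their slots form an $O(\eps_4)$-sparse family, to which we apply Corollary~\ref{cor:real} with $(\cF_3,A_2)$.

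Let $A$ consist of $J$, both sides of all tokens, the default edges in use, the embedded $k$-graphs $B$, and the edges of $A_2$ used by the pieces in $\cF_3$.

\step{4}{Absorbing}
Given $Z'$, take a perfect matching between $I$ and $J\cup Z'$, and put each selector into the state of its matched edge. This covers $J\cup Z'$ and one side of every selector token. Now go through each list of counters in order. By~\eqref{eq:counter}, each counter has a state that contains precisely the uncovered side of each of its input tokens. At the end, only one side of each final token is uncovered, and we cover it with the spare leaf of that token. By Lemma~\ref{lem:switch}(ii), we can place the centres of the pieces that realise the slots of each node so that they cover its $k$-graph $B$ and its chosen state. Thus every edge of $A\cup Z'$ is covered exactly once.
\end{proof}

\section{Proof of the main result}\label{sec:main}

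\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemmas~\ref{lem:approx} and~\ref{lem:large}. Put
\[
z:=\lceil\delta n^k\rceil\qquad\text{and}\qquad m:=|Z|-e(\cF_7)+z .
\]
Since $|Z|=\Theta(\eps_6n^k)$ and $e(\cF_7)=\Theta(\eps_7n^k)$, we have $|Z|/2\le m\le|Z|$. Let $A$ be given by Lemma~\ref{lem:absorb}. Let $B$ be the set of edges of $G$ outside $Y\cup Z\cup A$ that are not used in Lemmas~\ref{lem:approx} and~\ref{lem:large}. By~\ref{P1} and~\eqref{eq:typ}, $B$ has codegree $O(\eps_2n)$.

The pieces in $\cF_3$ and the spare leaves have $|A|+m$ edges in total. As the guests have $e(G)$ edges, it follows that $|Y\cup B|+|Z|=e(\cF_1)+e(\cF_7)+m$. Hence
\begin{equation}\label{eq:count}
|Y\cup B|=e(\cF_1)+z .
\end{equation}
Let $\beta:=e(\cF_1)/|Y\cup B|$, so that $\delta\le1-\beta=O(\delta/\eps_1)$. Let $g:=l-h+1+b$ be the number of inner vertices of a piece.

\step{1}{A fractional cover of $B$}
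We construct a probability distribution on the embeddings of each piece in $\cF_1$ into $Y\cup B$, such that every edge of $Y\cup B$ has load exactly $\beta$.

For each $e\in B$, fix an identification of $e$ with an edge of the model that contains $x$. Spread weight $\beta$ uniformly over all extensions of $e$ to a cone whose other edges lie in $Y$. By Fact~\ref{fact:rooted}, each edge of $Y$ receives weight at most $\eps_2\eps_1^{-O(1)}$. So these cones, regarded as slots with one apex, form an $\eps_2\eps_1^{-O(1)}$-sparse family. Spread the weight of each uniformly over its realisations in $(\cF_1,Y)$.

This gives weights on embeddings of pieces, under which each edge of $B$ has load $\beta$. By Lemma~\ref{lem:real}, each piece and each edge of $Y$ has load $O(\eps_2^{2/3})$, and each pair $(H,v)$ has load $O(\eps_1^{1/2})$. By~\eqref{eq:ext} and~\eqref{eq:real}, a single embedding has weight at most
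\[
\eps_1^{-O(1)}n^{-(l+1-k)}n^{-(k-h+b)}=\eps_1^{-O(1)}n^{-g}.
\]

Raise the total weight of each piece to $1$ by adding a multiple of the uniform distribution on its embeddings into $Y$. Each such embedding receives at least $n^{-g}/2$ and at most $\eps_1^{-O(1)}n^{-g}$ in this way. Write the resulting load of $e\in Y$ as $\beta-f(e)$. Then $|f(e)|\le\eps_2^{1/2}$ by~\ref{P3}. The loads of all edges sum to $e(\cF_1)=\beta|Y\cup B|$, so $\sum_{e\in Y}f(e)=0$.

\step{2}{Correcting the loads}
Since $f$ sums to zero, we have
\[
f=\sum_{e,e'\in Y}\frac{f(e)}{|Y|}(e-e').
\]
Suppose the configuration in Lemma~\ref{lem:frac} has $u$ new vertices. For each pair $(e,e')$, map its two distinguished edges to $e$ and $e'$. By~\eqref{eq:typ}, there are at least $\eps_1^{O(1)}n^u$ ways to map the new vertices injectively into $V\sm(e\cup e')$ so that all edges lie in $Y$. This also holds if $e$ and $e'$ intersect, since coinciding faces only reduce the number of conditions. In all cases moves are mapped to moves, because none involves vertices of both distinguished edges.

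Averaging over these maps expresses $f$ as a combination of moves inside $Y$. A given move fixes $l+2$ vertices, so it arises from $O(n^{2k+u-l-2})$ choices of $e$, $e'$ and the map. Its coefficient therefore has absolute value at most $\eps_2^{1/2}\eps_1^{-O(1)}n^{k-l-2}$.

For each move $C(\psi,v)-C(\psi,w)$, spread its coefficient uniformly over the realisations of the slot $(\psi,\{v,w\})$ in $(\cF_1,Y)$. Add the share of each realisation to the weight of the embedding with $x\mapsto v$, and subtract it from the weight of the embedding with $x\mapsto w$. The total weight of each piece is unchanged, and the loads of the edges change by exactly $f$. An embedding is affected by at most $2n$ moves. So by~\eqref{eq:real} its weight changes by at most
\[
2n\cdot\eps_2^{1/2}\eps_1^{-O(1)}n^{k-l-2}\cdot n^{-(k-h+b)}\le n^{-g}/2 .
\]
Only embeddings into $Y$ are affected. Hence all weights remain non-negative, and none is more than doubled. We have obtained distributions under which every edge of $Y\cup B$ has load $\beta$, every pair $(H,v)$ has load $O(\eps_1^{1/2})$, and every embedding has probability at most $\eps_1^{-O(1)}n^{-g}$.

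\step{3}{Embedding the pieces in $\cF_1$}
We check the other conditions of Lemma~\ref{lem:choice}. A piece maps $j$ given inner vertices to given images with probability at most $\eps_1^{-O(1)}n^{-j}$. In particular, it uses a given resource with probability at most $\eps_1^{-O(1)}/n$, and two pairs $(H,v),(H,v')$ have joint load at most $\eps_1^{-O(1)}/n$.

Consider two edges of the model. By~\ref{F3}, we can order them so that the second has an inner vertex outside the first. Suppose the first has $j$ inner vertices. By~\ref{P2}, there are $O(n^j)$ pieces that can map it to a given edge. So two edges of $G$ have joint load at most $n^j\cdot\eps_1^{-O(1)}n^{-j-1}$.

Finally, a single guest contributes at most $\eps_1^{-O(1)}n^{-\alpha}$ to the load of an edge. For edges of the model with one inner vertex this follows from the codegree bound, and for the others from the fact that the guest has at most $n$ pieces. This bounds the joint load of an edge and a pair $(H,v)$.

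Apply Lemma~\ref{lem:choice} with $\theta=\alpha/3$. For each face $S$, use the function that counts the edges of an embedding containing $S$, divided by $n$. This embeds all pieces in $\cF_1$. The set $B'$ of unused edges of $Y\cup B$ has codegree at most $(1-\beta+2n^{-\xi})n\le\delta^{1/2}n$, and $|B'|=z$ by~\eqref{eq:count}.

\step{4}{Completion}
By Fact~\ref{fact:rooted} and~\eqref{eq:sparse}, we can extend the edges of $B'$ to edge-disjoint cones whose other edges lie in $Z_8$. As slots with one apex, these cones form an $O(\eps_8)$-sparse family. Apply Corollary~\ref{cor:real} with $(\cF_7,Z_6)$, and map the centres to the apexes. Now all pieces in $\cF_7$ are embedded, and they cover $B'$ and $e(\cF_7)-z$ edges of $Z$.

The unused edges of $G$ are precisely $A\cup Z'$ for a set $Z'\subseteq Z$ of size $|Z|-e(\cF_7)+z=m$. Lemma~\ref{lem:absorb} embeds all remaining vertices and covers exactly these edges. The different stages use disjoint lists in each absorbing guest, so every guest is embedded injectively.
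\end{proof}

\section{Applications}\label{sec:app}

The complete $k$-graph $K_n^{(k)}$ is $(n^{-\alpha},t,1)$-typical for all fixed $t$ and $\alpha<1$, provided that $n$ is large. In both applications we may assume that $\alpha$ is small in terms of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:R}]
Let $n:=km+k-1$. The trees have $m\binom n{k-1}=\binom nk$ edges in total. Each has $m+k-1\le n/2$ vertices, tree-width $k-1$ and codegree at most $n^{1-\alpha}$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GL}]
Counting the $k$-subsets of $[n]$ by their second smallest element gives $\sum_i i\binom{n-i-1}{k-2}=\binom nk$. The trees with between $n/4$ and $n/2$ edges have at least $c\binom nk$ edges in total, where $c>0$ depends only on $k$. So Theorem~\ref{thm:main} applies.
\end{proof}

Theorem~\ref{thm:main} needs some restriction on the codegree. For $k=3$, consider stars that consist of $\lceil0.7n\rceil$ edges through a common pair, together with at most one smaller star, with $\binom n3$ edges in total. There are at most $n^2/4.2+1$ stars. By Mantel's theorem, for large $n$ some triple contains none of their central pairs, so they do not decompose $K_n^{(3)}$. Condition~(ii) cannot be omitted either, since a family of tight cycles decomposes $G$ only if $k$ divides all vertex degrees of $G$.

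Neither obstruction affects Conjectures~\ref{conj:R} and~\ref{conj:GL}. To prove them in full for large trees, it remains to handle faces that lie in $n^{1-o(1)}$ edges. Our method does not cover such faces, because a single one of them can dominate the load of the face of the host to which it is mapped.

\end{document}
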